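# On Shrinking and Boundedly Complete Sequences in Banach Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Banach space $X$ with a basis such that no basic sequence in $X$, or in any quotient of $X$, is shrinking or boundedly complete. Thus every infinite dimensional subspace of a quotient of $X$ has a nonseparable dual and fails the Radon–Nikodým property. Both failures are witnessed by admissible block bases. This gives a negative answer to a problem of Odell, Rosenthal and Schlumprecht.

The norm is obtained as a fixed point from two coded trees, one of functionals and one of vectors. A single subsequence principle controls both trees.

## §1. Introduction

Let $(z_n)$ be a basic sequence in a Banach space. It is *shrinking* if each of its bounded block bases is weakly null. It is *boundedly complete* if none of its seminormalized block bases has bounded partial sums. As in [ORS], a block basis $(y_k)$ of $(z_n)$ is *admissible* if the support $F_k$ of $y_k$ with respect to $(z_n)$ satisfies $|F_k|\le\min F_k$ for every $k$.

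All spaces are real, and unexplained terminology follows [LT]. The letters $E,I,J$ denote intervals of $\mathbb N$, and $Ex$ is the restriction of a scalar sequence $x$ to $E$. A vector of $c_{00}$ is *rational* if its coordinates are rational.

We prove the following.

**Theorem 1.** *There is an infinite dimensional Banach space $X$ with a bimonotone basis such that every basic sequence in every quotient of $X$ has*

(a) *a seminormalized admissible block basis which is not weakly null, and*

(b) *a seminormalized admissible block basis with bounded partial sums.*

*In particular, no quotient of $X$ contains a basic sequence which is shrinking or boundedly complete.*

The basis of $c_0$ is shrinking, that of $\ell_1$ is boundedly complete, and a basis of a reflexive space is both. So the classical question whether every Banach space contains $c_0$, $\ell_1$ or a reflexive subspace has a much weaker form: must there be a basic sequence with at least one of the two properties?

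Gowers [G] answered the classical question with a space containing neither $\ell_1$ nor a shrinking basic sequence. His space has a boundedly complete basis, and its predual has a shrinking one. The later spaces without reflexive subspaces of Argyros, Arvanitakis and Tolias [AAT] and of Argyros and Motakis [AM] also contain sequences of one of the two kinds. As far as I know, no space lacking both was known. Theorem 1 shows that both can be absent even if one may pass to quotients.

An infinite dimensional space with a separable dual contains a shrinking basic sequence [LT, §1.b]. One with the point of continuity property, in particular one with the Radon–Nikodým property, contains a boundedly complete basic sequence [GhM]. Since separable dual spaces have the Radon–Nikodým property, we obtain the next result.

**Corollary 2.** *Let $Y$ be an infinite dimensional closed subspace of a quotient of $X$. Then $Y^*$ is nonseparable, $Y$ fails the point of continuity and Radon–Nikodým properties, and $Y$ is not isomorphic to a dual space.*

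Odell, Rosenthal and Schlumprecht [ORS] showed that something remains of the shrinking property when $\ell_1$ is absent. In such a space there is a basic sequence, cut into consecutive groups of increasing size, for which every bounded choice of one vector from the span of each group is weakly null. They asked whether one can arrange that all bounded admissible block bases are weakly null. No quotient of $X$ contains $\ell_1$, so Theorem 1 answers this.

**Corollary 3.** *The Problem in* [ORS, §1] *has a negative answer. Every infinite dimensional closed subspace of a quotient of $X$ is a counterexample.*

The construction draws on several earlier ideas. Coding goes back to Maurey and Rosenthal [MR]. The weighted operations and rapidly increasing averages come from [S] and [GM], and the coded tree of functionals from [G]. Summing the weighted seminorms in $\ell_p$, and studying their coordinatewise limits, follows [G] and [OS]. Obtaining bounded sums of vectors by constraining the norming functionals is the idea of [AM]. Our tree seminorms are modelled on Hagler's space [H]. A quotient $c_0(\Gamma)$ of the dual appears there and in [AT]. Ferenczi [F] carried Gowers–Maurey arguments over to quotients of subspaces.

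We now state the main tool. Order the finite sequences of rational vectors, including the empty sequence, by extension $\preceq$. A *coding* is an injection $\sigma$ of this set into $\mathbb N$ which increases strictly under extension, and for which $\sigma(v)$ exceeds the supports of all terms of $v$.

A *family* is a sequence $(G_j)$ of symmetric sets of rational vectors, containing $0$ and closed under restriction to intervals, such that the elements of $G_j$ are supported in $[j,\infty)$. A coding and a family determine the tree
$$T=\{(g_1,\dots,g_d): g_i\in G_{\sigma(g_1,\dots,g_{i-1})}\text{ for all }i\le d\}.$$
We call $\sigma(g_1,\dots,g_{i-1})$ the *weight* of the term $g_i$. Note that
$$\text{if consecutive terms have weights } j<j',\text{ the first is supported in }[j,j'). \tag{1}$$
If $w$ is a node or an infinite branch of $T$, let $w_J$ be the sum of its terms with weight in $J$.

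Fix $q\in\{1,4\}$. For a scalar sequence $x$, a node $v$ and a finite interval $J$, put
$$p_{v,J}(x)=\sup\{|\langle Ew_{J'},x\rangle| : v\preceq w\in T,\ J'\subset J,\ E\text{ an interval}\},$$
$$p_J(x)=\max_A\Big(\sum_{v\in A}p_{v,J}(x)^q\Big)^{1/q}.$$
Here $A$ runs over the antichains of $T$ *allowed for* $J$, meaning that $\sigma(v)\le\min J$ for all $v\in A$. For any interval $J$ put
$$P_J(x)=\sup\Big\{\Big(\sum_k p_{J_k}(x)^4\Big)^{1/4}: J_1<J_2<\cdots\text{ finite subintervals of }J\Big\}.$$
We write $P=P_{\mathbb N}$ and $P_{>a}=P_{(a,\infty)}$. The vectors $Ew_{J'}$ occurring in one such expression use pairwise disjoint sets of weights.

Clearly $P_J(Ex)\le P_J(x)$. An antichain allowed for $J$ is allowed for its subintervals. Hence, for adjacent intervals $J<J'$,
$$P_J^4+P_{J'}^4\le P_{J\cup J'}^4,\qquad P_{J\cup J'}\le P_J+P_{J'}. \tag{2}$$

For a nonnegative sequence $c$, define $\hat p_J(c)$ and $\hat P_J(c)$ by the same formulas, with $p_{v,J}(x)$ replaced by
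$$\max\{c(\sigma(u)):v\preceq u\in T,\ \sigma(u)\in J\}\qquad(\max\emptyset=0).$$
Then $\hat P_J$ is monotone and sublinear, and satisfies (2). It is at most the $\ell_q$-norm of $c$ on $J\cap\sigma(T)$.

Put $\rho(x)=(\sup_{g\in G_j}\langle g,x\rangle)_j$. By (1), a node has at most one term of weight $\le a$ whose support meets $[a,\infty)$. Therefore
$$P_J(x)=\hat P_J(\rho(x))\quad\text{if }J\subset[1,a]\text{ and }x\text{ vanishes on }[1,a]. \tag{3}$$

Given sequences $(x^l_i)_i$, $1\le l\le d$, and indices $i_1<\dots<i_{2d}$, write
$$\Delta_l=x^l_{i_{2l-1}}-x^l_{i_{2l}},\qquad \Delta_I=\sum_{l\in I}\Delta_l .$$

**Tree Principle.** *Suppose that $P(x^l_i)\le1$ for all $l\le d$ and all $i$. Every infinite subset of $\mathbb N$ contains an infinite set $M$ for which there is an integer $a$ such that*
$$P_{>a}(\Delta_I)\le 11\,r^{1/q}\,|I|^{1/4}$$
*for all $i_1<\dots<i_{2d}$ in $M$ and all intervals $I\subset[1,d]$. Here $r$ is the number of distinct sequences among $(x^l_i)_i$, $l\in I$.*

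Theorem 1 is proved in §2, and the Tree Principle in §3.

## §2. Proof of Theorem 1

Put
$$n_0=2,\qquad m_1=20,\qquad n_j=n_{j-1}^{4m_j},\qquad m_{j+1}=n_j\quad(j\ge1).$$
Then $\theta=\sum_j1/m_j\le1/10$ and $n_j\ge2^{4m_j}\ge m_j^{16}$. Also $\sqrt{n_j}$ is an integer for $j\ge1$. Fix a coding $\sigma^+$ with even values and a coding $\sigma^-$ with odd values.

Let $\mathcal K$ be the set of families $(K_j)$ with $\|g\|_\infty\le1/m_j$ for all $g\in K_j$. It is a complete lattice under inclusion. We define a map of $\mathcal K$ into itself in three steps.

*The norm.* Given $(K_j)$, let $|x|_j=\sup_{g\in K_j}\langle g,x\rangle$. Let $T^+$ be the tree determined by $\sigma^+$ and $(K_j)$, and let $P^+$ be its seminorm with $q=1$. From now on $\rho(x)=(|x|_j)_j$. For $x\in c_{00}$ and $t\ge0$ put
$$R_t(x)=\sup_k\Big(\sum_{t<j\le k}\big|[k,\infty)x\big|_j^4\Big)^{1/4},$$
$$H_t(x)=\max\{\|x\|_\infty,\ R_t(x),\ P^+_{>t}(x)\},\qquad \|x\|=H_0(x).$$
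Both $R_0(x)$ and $P^+(x)$ are at most $\sum_j|x|_j$. So $\|x\|_\infty\le\|x\|\le\|x\|_{\ell_1}$, and also $\|Ex\|\le\|x\|$. Norms of functionals always refer to the dual norm. Put
$$[x]_n=\sup\Big\{\Big(\sum_{i=1}^n\|E_ix\|^2\Big)^{1/2}:E_1<\dots<E_n\Big\}.$$

*The vectors.* For $t\ge1$ let $B_t$ be the set of rational vectors $x$ supported in $[t,\infty)$ such that
$$[x]_{n_t^2}\le m_t,\qquad H_t(x)\le m_tn_t^{-1/4}. \tag{4}$$
Let $T^-$ be the tree determined by $\sigma^-$ and the family $(B_t)$. Let $P^-$ be its seminorm with $q=4$.

*The functionals.* Let $K'_j$ consist of all $f/m_j$, with $f$ rational, for which the following holds. There are intervals $E_1<\dots<E_n$ in $[j,\infty)$, with $n\le n_j$, covering the support of $f$. There are also numbers $\lambda_i\ge0$ with $\sum\lambda_i^2\le1$, such that
$$\|E_if\|\le\lambda_i,\qquad P^-_{>j}\Big(\sum_{i\in I}E_if\Big)\le\Big(\sum_{i\in I}\lambda_i^2\Big)^{1/2} \tag{5}$$
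for all $i$ and all intervals $I\subset[1,n]$.

Then $(K'_j)\in\mathcal K$. Enlarging $(K_j)$ increases $\|\cdot\|$ and each $H_t$. It therefore shrinks each $B_t$, decreases $P^-$ and the dual norm, and enlarges $(K'_j)$. An order preserving map of a complete lattice into itself has a fixed point [T]. We fix a family with $K'_j=K_j$ for all $j$, and let $X$ be the completion of $(c_{00},\|\cdot\|)$.

The unit vectors form a bimonotone basis of $X$. From the definitions,
$$|x|_j\le\|x\|,\qquad |x|_j\le [x]_{n_j}/m_j,\qquad P^-_{>j}(g)\le1/m_j\quad(g\in K_j). \tag{6}$$

The norm is the supremum over the set $\mathcal N$ consisting of the $\pm e_n^*$ and the finite sums of the following two types, where $\|\alpha\|_{\ell_{4/3}}\le1$.

(R) $\ f=\sum_{j\le k}\alpha_j[k,\infty)g_j$, with $g_j\in K_j$.

(P) $\ f=\sum_k\alpha_k\sum_{v\in A_k}\pm E_{k,v}(w_{k,v})_{J_{k,v}}$. Here $J_1<J_2<\cdots$, the antichain $A_k$ is allowed for $J_k$, $v\preceq w_{k,v}\in T^+$, and $J_{k,v}\subset J_k$.

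In both cases $f=\sum_jf^j$, where the part $f^j$ of weight $j$ belongs to $[-1,1]K_j$. Moreover $|\sum_{j>t}f^j(x)|\le H_t(x)$ for all $t$ and $x$. In type (P) only even weights occur.

Let $(x_t)$ be finitely many vectors, and suppose that all indices $t$ are odd or that there is only one index. Split $\sum_{j,t}f^j(x_t)$ according as $j<t$, $j=t$ or $j>t$. This gives
$$\Big\|\sum_tx_t\Big\|\le\sum_j\Big|\sum_{t>j}x_t\Big|_j+\sup_k\Big(\sum_{t\le k}\big|[k,\infty)x_t\big|_t^4\Big)^{1/4}+\sum_tH_t(x_t). \tag{7}$$

**Lemma 4.** (a) *Let $x_t\in B_t$, with indices as in* (7), *and let $\sum\mu_t^2\le1$. Then*
$$\Big[\sum_{t>j}\mu_tx_t\Big]_{n_j}\le3\quad\text{for all }j\ge0.$$
*In particular, the elements of every $B_t$ have norm at most $3$.*

(b) *$P^-(f)\le2\|f\|$ for all $f\in X^*$.*

*Proof.* (a) Put
$$\Phi(s,n)=\Big[\sum_{t>s}\mu_tx_t\Big]_n,\qquad \varphi_d=\sup\{\Phi(s,n_s^d):s\ge0,\ m_{s+1}\ge d\}.$$
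Each $\varphi_d$ is finite, and $\varphi_d=0$ for large $d$.

Let $m_{s+1}\ge d$ and $n=n_s^d$. Then $n\le n_t^{1/4}$ for all $t>s$. Apply (7) on each of $n$ successive intervals and take the $\ell_2$-sum. By (6) and (4),
$$\begin{aligned}\Phi(s,n)&\le\sum_j\frac{\Phi(\max(s,j),nn_j)}{m_j}+\Big(\sum_{t>s}\mu_t^2\frac{[x_t]^2_{nn_t}}{m_t^2}\Big)^{1/2}+\sqrt n\sum_{t>s}H_t(x_t)\\&\le\sum_j\frac{\Phi(\max(s,j),nn_j)}{m_j}+2.\end{aligned}$$

Let $s'=\max(s,j)$, so that $nn_j\le n_{s'}^{d+1}$. If $m_{s'+1}\ge d+1$, then $\Phi(s',nn_j)\le\varphi_{d+1}$. Otherwise $m_{s'+1}=d$. In that case we remove the term $t=s'+1$ and estimate it by (4), obtaining $\Phi(s',nn_j)\le d+\varphi_{d+1}$.

Thus $\varphi_d\le2+\theta(d+\varphi_{d+1})$, and
$$\varphi_1\le\sum_{d\ge1}\theta^{d-1}(2+\theta d)\le3.$$

(b) $P^-(f)$ is a supremum of values $f(z)$. Here $z$ is a combination of the vectors $Ew_{J'}$ from one expression in the definition of $P^-$, with coefficients $\alpha$ in the unit ball of $\ell_{4/3}$. Sorting by weights, write $z=\sum z_t$ with $t$ odd and $z_t\in[-1,1]B_t$. We apply (7).

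For $g\in K_j$ we have $|g(\sum_{t>j}z_t)|\le P^-_{>j}(g)\le1/m_j$. So the first term in (7) is at most $\theta$. By (1), for a given $k$ each vector $Ew_{J'}$ contributes at most one summand to the second term. Since $|x|_t\le1$ on $B_t$, that term is at most $\|\alpha\|_{\ell_4}\le1$. The third term is at most $\theta$. Hence $\|z\|\le2$. ∎

We next establish upper estimates. Write $x_I=\sum_{l\in I}x_l$.

**Lemma 5.** *Let $x_1<\dots<x_L$ be nonzero vectors of norm at most $1$ which vanish on $[1,a]$. Suppose that $C\ge1$ and that for every interval $I\subset[1,L]$,*
$$P^+_{>a}(x_I)\le C\sqrt{|I|},\qquad \hat P^+_{[1,a]}\Big(\Big(\sum_{l\in I}\rho(x_l)^2\Big)^{1/2}\Big)\le C\sqrt{|I|}.$$
*Then for every $n$,*
$$\Big[\sum_{l=1}^Lx_l\Big]_n\le3C\sqrt L+2\min\Big\{\sqrt n,\ \Big(\sum_l[x_l]_n^2\Big)^{1/2}\Big\}.$$

*Proof.* Let $D=\max_I\|x_I\|/\sqrt{|I|}$. We claim that
$$|x_I|_j\le\Big(\sum_{l\in I}|x_l|_j^2\Big)^{1/2}+\frac{D\sqrt{2|I|}}{m_j}. \tag{8}$$
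Take $f/m_j\in K_j$, with $E_i$ and $\lambda_i$ as in (5). The *range* of a vector is the smallest interval containing its support.

For $l\in I$, consider those $i$ for which $E_i$ meets the range of $x_l$ and of no other summand of $x_I$. They form an interval $I_l$. Condition (5) passes to $I_l$ and is homogeneous. So these indices contribute at most $(\sum_{i\in I_l}\lambda_i^2)^{1/2}|x_l|_j$ to $f(x_I)/m_j$.

Each of the other relevant $E_i$ meets $r_i\ge2$ ranges, and $\sum r_i\le2|I|$. These indices contribute at most $m_j^{-1}\sum\lambda_iD\sqrt{r_i}$. The Cauchy–Schwarz inequality now gives (8). The same argument applies to the vectors $[k,\infty)x_l$, with the same $D$.

By (8), Minkowski's inequality, (2) and (3),
$$R_0(x_I)\le(1+2\theta D)\sqrt{|I|},\qquad P^+(x_I)\le(2C+2\theta D)\sqrt{|I|}.$$
Hence $D\le2C+D/5$, and so $D\le3C$.

Finally, the restriction of $\sum x_l$ to an interval is some $x_I$ plus restrictions of at most two further $x_l$. Taking the $\ell_2$-sum over $n$ successive intervals gives the assertion. ∎

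**Lemma 6.** *Let $(x_i)$ be a block sequence with $\|x_i\|\le1/2$, and let $n\in\mathbb N$. There are an integer $a$ and an infinite set $M$ such that every sum $x=\sum_{l=1}^n(x_{i_{2l-1}}-x_{i_{2l}})$, with $i_1<\dots<i_{2n}$ in $M$, satisfies*
$$[x]_n\le20\sqrt n,\qquad P^+_{>a}(x)\le6n^{1/4}.$$
*Consequently $X$ does not contain $\ell_1$.*

*Proof.* The Tree Principle with $r=1$ gives $a$ and $M$ with $P^+_{>a}(\Delta_I)\le6|I|^{1/4}$. We may assume that $\rho(x_i)$ converges coordinatewise along $M$, say to $c$. By (3), $\hat P^+_{[1,a]}(c)\le1/2$.

After finitely many indices are deleted, the $x_i$ vanish on $[1,a]$ and $\hat P^+_{[1,a]}(\max_l\rho(\Delta_l))\le2$. So Lemma 5 applies to $(\Delta_l)$ with $C=6$.

A copy of $\ell_1$ in $X$ would yield a block sequence equivalent to the basis of $\ell_1$. The first estimate excludes this. ∎

To handle quotients we must approximate arbitrary functionals by finitely supported ones. Let $X_0=[e_n^*]\subset X^*$. By bimonotonicity,
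$$\operatorname{dist}(f,X_0)=\lim_k\|[k,\infty)f\|.$$
Let $\Gamma$ be the set of infinite branches of $T^+$. For $b\in\Gamma$, the coordinatewise sum $b^*$ of the terms of $b$ has norm at most $1$.

**Lemma 7.** *The map $e_b\mapsto b^*+X_0$ extends to an operator $U:c_0(\Gamma)\to X^*/X_0$. Every element of the unit ball of $X^*/X_0$ has a preimage of norm at most $2$.*

*Proof.* Distinct branches $b_1,\dots,b_n$ pass through pairwise incomparable nodes. So $\|\sum\pm(b_i)_{[a,\infty)}\|\le1$ for large $a$. Thus $U$ exists and $\|U\|\le1$.

Let $V$ be the image under $U$ of the unit ball. We claim that if $f$ is in the weak\* closure of $\mathcal N$, then $f+X_0$ is within $\theta$ of $V$. We pass to subsequences freely.

First consider a weak\* limit of elements of $K_j$. Along the sequence, at most one of the intervals $E_i$ in (5) has a bounded left end and an unbounded right end. Hence the limit is within $1/m_j$ of $X_0$.

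This proves the claim for limits of functionals of type (R): either $k$ is constant, or $k\to\infty$ and the limit is zero. The coordinate functionals are trivial.

For a sequence of type (P), assume that each $\alpha_k$ and each part $f^j$ converges. Assume also that each end of each $J_k$ is eventually constant or tends to infinity. Parts whose weights tend to infinity vanish in the limit.

Suppose first that no $J_k$ has a constant left end and an unbounded right end. Then $f$ is a finite or infinite sum over the limiting finite intervals. This sum converges in norm, because the limiting coefficients lie in $\ell_{4/3}$. Hence $\operatorname{dist}(f,X_0)\le\theta$.

Otherwise some $J_k$ tends to $[a,\infty)$. The earlier intervals contribute a functional within $\sum_{j<a}1/m_j$ of $X_0$, and the later ones contribute nothing. We may assume that $A_k$ and the signs are constant. For $v\in A_k$ we may assume that each node either eventually precedes $w_{k,v}$ or eventually does not. The nodes which eventually precede $w_{k,v}$ form a chain through $v$.

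If this chain is an infinite branch $b$, then $E_{k,v}(w_{k,v})_{J_{k,v}}$ has limit $0$ or $b^*$, modulo $X_0$. If the chain has a last node $u$, the weights of $w_{k,v}$ beyond $\sigma^+(u)$ tend to infinity. The limit is then within $1/m_{\sigma^+(u)}$ of $X_0$, and it is zero if $\sigma^+(u)<a$. Different $v$ give different $b$ or $u$. The claim follows.

Now let $x^{**}\in X_0^\perp$. Since $X$ is separable and does not contain $\ell_1$, $x^{**}$ is the weak\* limit of a bounded sequence in $X$ [OR]. Every element of the unit ball of $X^*$ is the barycenter of a probability measure on the weak\* closure of $\mathcal N$. By dominated convergence, this closure norms $x^{**}$. The claim gives
$$\|x^{**}\|\le\|U^*x^{**}\|+\theta\|x^{**}\|.$$
So $U^*$ is bounded below by $9/10$, and the lemma follows. ∎

From now on $Z$ is a closed subspace of $X$, and $Q:X\to X/Z$ is the quotient map. The next lemma shows that the constraint in (5) leaves enough functionals.

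**Lemma 8.** *Let $j\ge1$, $L=n_j$ and $\delta>0$. Let $(x^l_i)_i$, $l\le L$, be weakly null sequences in $X$ with $\|Qx^l_i\|>\delta$. For every infinite set $M$ and every $k_0$, there are $s_1<\dots<s_L$ in $M$, $f\in Z^\perp$, and $g\in K_j$ supported beyond $k_0$, such that*
$$\|f-g\|\le\frac1{m_j},\qquad f\Big(\sum_lx^l_{s_l}\Big)\ge\frac{\delta\sqrt L}{400m_j}.$$

*Proof.* We shrink $M$ several times. Choose norm one elements of $Z^\perp$ exceeding $\delta$ at the $x^l_i$. Pass to weak\* convergent subsequences, subtract the limits and divide by $2$. This gives weak\* null sequences $(f^l_i)_i$ in the unit ball of $Z^\perp$. We may assume that
$$f^l_i(x^l_i)\ge\frac\delta3,\qquad |f^l_i(x^{l'}_{i'})|\le\frac{\delta}{24L}\quad(i\ne i').$$
Form the differences $\Delta_l$ from the $f^l_i$. Put $\Delta=\Delta_{[1,L]}$ and $s_l=i_{2l-1}$. Then $\Delta(\sum_lx^l_{s_l})\ge\delta L/4$.

By Lemma 4(b) and the Tree Principle with $q=4$ and $r\le|I|$, we may assume that for some $a\ge j$,
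$$P^-_{>a}(\Delta_I)\le22\sqrt{|I|}.$$

We may also assume that $\operatorname{dist}(\Delta_I,X_0)\le5$. Indeed, let $c^l_i$ be preimages under $U$ of the classes of the $f^l_i$, of norm at most $2$. Arrange that $c^l_i\to c^l$ pointwise. Arrange also that there are increasing finite sets $\Gamma_i$ with
$$|c^l_i|\le\frac1{2L}\ \text{ off }\Gamma_i,\qquad |c^l_{i'}-c^l|\le\frac1{2L}\ \text{ on }\Gamma_i\quad(i<i').$$
At each point of $\Gamma$, all but at most one of the differences $c^l_{i_{2l-1}}-c^l_{i_{2l}}$ have modulus at most $1/L$. The remaining one has modulus at most $4$.

Increase $k_0$ so that $k_0\ge a$. We now choose the indices, together with integers $k_0<k_1<\dots<k_L$. Given $k_{l-1}$, take $i_{2l-1}<i_{2l}$ so large that $\|[1,k_{l-1}]\Delta_l\|\le1/L$. Then take $k_l$ with $\|(k_l,\infty)\Delta_I\|\le6$ for all intervals $I\subset[1,l]$.

Put $h_l=(k_{l-1},k_l]\Delta$. For $I=[l,l']$ and $E=(k_{l-1},k_{l'}]$,
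$$h_I-\Delta_I=E\Delta_{[1,l)}+E\Delta_{(l',L]}-[1,k_{l-1}]\Delta_I-(k_{l'},\infty)\Delta_I,$$
which has norm at most $13$. Perturb each $h_l$ within its interval to make it rational. We then have $\|h_I-\Delta_I\|\le14$ and $\|h_l\|\le16$. By Lemma 4(b),
$$P^-_{>a}(h_I)\le22\sqrt{|I|}+28\le50\sqrt{|I|}.$$

Since $|h_I(x)|\le16\sqrt{|I|}\,[x]_{n_j}$ for all $x$, (3) and Lemma 4(a) give
$$P^-_{(j,a]}(h_I)\le\Big(\sum_{t>j,\ t\text{ odd}}\ \sup_{x\in B_t}h_I(x)^2\Big)^{1/2}\le48\sqrt{|I|}.$$
So $h_{[1,L]}/(100\sqrt L)$ satisfies (5) with $\lambda_l=1/\sqrt L$. The required functionals are
$$g=\frac{h_{[1,L]}}{100m_j\sqrt L},\qquad f=\frac{\Delta}{100m_j\sqrt L}.\qquad ∎$$

Fix a normalized basic sequence $(z_n)$ in $X/Z$. Call a sequence $(y_i)$ in $X/Z$ *short* if there is $D$ such that, up to an error tending to zero, $y_i$ is a combination of at most $D$ of the $z_n$, whose indices tend to infinity with $i$. These combinations have admissible supports for large $i$. A *row* is a weakly null block sequence $(x_i)$ of rational vectors in $X$ such that $(Qx_i)$ is short.

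Rows are obtained by the following *lifting procedure*. Let $(y_i)$ be short and norm separated, with $\|y_i\|<C$. Lift the $y_i$ to vectors of norm less than $C$. Since $X$ does not contain $\ell_1$, the lifts have a weak Cauchy subsequence [R]. Take differences and apply a gliding hump argument. This gives a row $(x_i)$ with $\|x_i\|\le2C$ and
$$\|Qx_i-(y_{s_{2i-1}}-y_{s_{2i}})\|\to0$$
for some $s_1<s_2<\cdots$.

**Lemma 9.** *For each $n\ge2$ there are a row $(x_i)$ and an integer $a$ such that, for all $i$,*
$$[x_i]_n\le1,\qquad P^+_{>a}(x_i)\le n^{-1/4},\qquad \|Qx_i\|>1/400.$$

*Proof.* Lifting $(z_i)$ gives a row $(u_i)$ with $\inf\|Qu_i\|>0$. A seminormalized weakly null sequence has a subsequence generating a spreading model in which coordinate projections have norm one [BL]. Pass to such a subsequence of $(Qu_i)$. Let $\psi(k)$ be the norm of the sum of $k$ basis vectors of the spreading model.

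The function $\psi$ is nondecreasing. The functional $f$ in Lemma 8 has norm at most $2$, so
$$\inf_j\ \psi(n_j)\,m_j/\sqrt{n_j}>0.$$
It follows that $\psi(nk)\ge\frac12\sqrt n\,\psi(k)$ for some $k$. For otherwise $\psi(k)=O(k^{1/2-\varepsilon})$ for some $\varepsilon>0$, which is impossible since $m_j\le\log_2n_j$.

Apply the lifting procedure to far out successive sums of $k$ terms of $(Qu_i)$, with $C=2\psi(k)$. Divide the resulting row by $8\psi(k)$ and apply Lemma 6. Successive sums $x$ as in that lemma form a row.

Up to a vanishing error, $8\psi(k)Qx$ is a signed sum of $4nk$ distinct terms of $(Qu_i)$, half of the signs being positive. So the lower limit of $\|Qx\|$ is at least
$$\frac{\psi(nk)}{8\psi(k)}\ge\frac{\sqrt n}{16}.$$
Divide the row by $20\sqrt n$ and delete finitely many terms. ∎

We now produce vectors and functionals of any prescribed weight. All rows used in the next proof are selected before any of their terms. This is what makes the final block bases admissible.

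**Lemma 10.** *There is an absolute constant $\kappa>0$ with the following property. For every $t\ge1$ there are a row $(x_i)$ in $B_t$ and functionals $f_i\in Z^\perp$, $g_i\in K_t$, such that the supports of the $g_i$ tend to infinity and*
$$\|f_i-g_i\|\le1/m_t,\qquad f_i(x_i)\ge\kappa.$$

*Proof.* Put $L=n_t$. In each row given by Lemma 9, pass to a subsequence along which $\rho(x_i)$ converges coordinatewise, say to $c$. By the definition of $R_0$, (3) and (6),
$$\|c\|_{\ell_4}\le1,\qquad \hat P^+(c)\le1,\qquad c(j)\le1/m_j\ \text{ if }n_j\le n.$$
By (2), the tails of $c$ tend to zero for $\hat P^+$, as they do in $\ell_4$.

We can therefore choose such rows $(x^l_i)_i$, $l=1,2,\dots$, each with $n\ge L^4$, and finite intervals $t<J_1<J_2<\cdots$ as follows. The limit $c^l$ of the $l$-th row satisfies $c^l(j)\le1/m_j$ for $j<\min J_l$. The part of $c^l$ beyond $J_l$ is at most $1/L$, both in $\ell_4$ and for $\hat P^+$.

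For $v\in T^+$ let
$$h_l(v)=\max\{c^l(\sigma^+(u)):v\preceq u\in T^+,\ \sigma^+(u)\in J_l\}.$$
Pass to a subsequence of the rows so that $h_l\to h$ pointwise. Then $\sum_{v\in A}h(v)\le1$ for every antichain $A$. We may further assume that
$$h_l(v)\le h(v)+1/\max J_{l'}\quad\text{whenever }l'<l\text{ and }\sigma^+(v)\le\max J_{l'}.$$
Keep the first $L$ rows.

Let $I\subset[1,L]$ and $\bar c=\sum_{l\in I}J_lc^l$. Then $\hat p^+_J(\bar c)\le3$ for every finite $J$. To see this, let $l'$ be the first element of $I$ with $k=\max J_{l'}\ge\min J$. The summand $l'$ contributes at most $1$. An antichain $A$ allowed for $J$ has at most $k$ elements. So the later summands, being disjointly supported, together contribute at most $\sum_{v\in A}(h(v)+1/k)\le2$.

In a disjoint collection of intervals, fewer than $|I|$ meet two or more of the $J_l$, $l\in I$. The others contribute at most $|I|$ to the sum of fourth powers. Hence $\hat P^+(\bar c)^4\le82|I|$. Since $L\sum_{j>t}1/m_j\le2$, we obtain
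$$\hat P^+_{>t}\Big(\sum_{l\in I}c^l\Big)\le7|I|^{1/4},\qquad \Big\|(t,\infty)\sum_{l\in I}c^l\Big\|_{\ell_4}\le4|I|^{1/4}. \tag{9}$$

Choose $a\ge t$ with $P^+_{>a}(x^l_i)\le1/L$ for all $l\le L$ and all $i$. There is an infinite set $M$ with the following property. Whenever $s_1<\dots<s_L$ lie in $M$, the vectors $u_l=x^l_{s_l}$ are successive, vanish on $[1,a]$, and satisfy
$$\sum_{j\le k_l}\big|\,|u_l|_j-c^l(j)\big|\le1/L.$$
Here $k_1=a$, and $k_l=\max\operatorname{supp}u_{l-1}$ for $l>1$.

Let $u=\sum_lu_l$. We have $P^+_{>a}(u_I)\le1$, and (9) gives
$$\hat P^+_{(t,a]}\Big(\sum_{l\in I}\rho(u_l)\Big)\le8|I|^{1/4}.$$
By (3), $P^+_{>t}(u)\le9L^{1/4}$.

To estimate $R_t(u)$, fix $k$. The first $u_l$ whose support meets $[k,\infty)$ contributes at most $1$. By (9), the later ones together contribute at most $4L^{1/4}+1$. Thus
$$H_t(u)\le9L^{1/4}.$$

Since $|u_l|_j\le1/m_j$ for $j\le t$, Lemma 5 applies to $(u_l)$ with $C=9$. It gives $[u]_{L^2}\le29\sqrt L$. Therefore
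$$x=\frac{m_t}{30\sqrt L}\,u\in B_t.$$

Apply Lemma 8, with $j=t$ and $\delta=1/400$, to ever smaller tails of $M$ and ever larger $k_0$. The resulting vectors $x$ can be taken successive. They form a row, because they are fixed linear combinations of terms from $L$ fixed rows. The lemma holds with $\kappa=1/(30\cdot400^2)$. ∎

*Proof of Theorem 1.* By Lemma 4(a), the vectors in Lemma 10 satisfy
$$\kappa/2\le\|Qx_i\|\le\|x_i\|\le3.$$
In each part we recursively choose a weight $t_k$, and then one triple $(x_k,f_k,g_k)$ from the sequence which Lemma 10 provides for $t=t_k$. By going far enough along that sequence, we find a vector $y_k$ with
$$\|Qx_k-y_k\|\le2^{-k-2}\kappa,$$
whose support with respect to $(z_n)$ is admissible and follows that of $y_{k-1}$. Thus $(y_k)$ is a seminormalized admissible block basis of $(z_n)$.

(a) Take $t_k=\sigma^+(g_1,\dots,g_{k-1})$. Require also that $g_k$ is supported beyond $x_1,\dots,x_{k-1}$. Since rows are weakly null, we can further require that $\sum_{i<k}|f_i(x_k)|\le2^{-k}$.

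Then $(g_k)$ is a branch of $T^+$, and $\sum\|f_k-g_k\|\le\theta$. So $\sum f_k$ converges weak\* to some $f\in Z^\perp=(X/Z)^*$. We have
$$f(x_k)\ge\kappa-2^{-k}-3\sum_{i>k}1/m_{t_i}.$$
Hence $\liminf f(y_k)\ge\kappa$, and $(y_k)$ is not weakly null.

(b) Take $t_k=\sigma^-(x_1,\dots,x_{k-1})$. Then $(x_k)$ is a branch of $T^-$. By Lemma 4(b), for every $n$ and every $f\in X^*$,
$$\Big|f\Big(\sum_{k\le n}x_k\Big)\Big|\le P^-(f)\le2\|f\|.$$
So $\|\sum_{k\le n}y_k\|\le2+\kappa$ for all $n$. ∎

## §3. Proof of the Tree Principle

The conclusion persists when $M$ is made smaller or $a$ larger. We may therefore treat the intervals $I$ one at a time, and it suffices to consider $I=[1,d]$. We shrink the index set repeatedly, always calling it $M$.

We first assign to each index an interval of weights. Assume that $\lim_iP_{(a,b]}(x^l_i)$ exists for all $a<b$ and all $l$. By the first inequality in (2), there is $a\ge4d$ such that these limits are less than $1/(4d)$ for all $b$ and $l$. The same inequality shows that $P_{>b}(x^l_i)\to0$ as $b\to\infty$, for fixed $i$ and $l$.

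We can thus choose successive finite intervals $J_i>a$, $i\in M$, such that for all $l$,
$$P_{(a,\min J_i)}(x^l_i)+P_{>\max J_i}(x^l_i)\le\frac1{2d}. \tag{10}$$
Put $k_i=\max J_i$ and $\eta_i=k_i^{-2}$.

Next assume that
$$h(v)=\lim_i\max_lp_{v,J_i}(x^l_i)$$
exists for every $v\in T$. The function $h$ is nonincreasing along the tree, and $\sum_{v\in A}h(v)^q\le r$ for every antichain $A$.

For $\eta>0$, the set $T_\eta=\{v:h(v)>\eta\}$ is therefore a subtree whose antichains have bounded size. So it is the union of finitely many infinite branches and a finite set. Only countably many infinite branches arise in this way as $\eta$ varies. For each such branch $b$, we may assume that
$$\gamma^l_b=\lim_i\langle b_{J_i},x^l_i\rangle$$
exists. Note that $|\gamma^l_b|\le h(v)$ for all nodes $v$ of $b$.

Finally, arrange that the following hold for all $i'<i$ in $M$ and all $l$.

(i) $p_{v,J_i}(x^l_i)\le h(v)+\eta_{i'}$ whenever $\sigma(v)\le k_{i'}$.

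(ii) Each $v\in T_{\eta_{i'}}$ with $\sigma(v)\ge\min J_i$ lies on an infinite branch of $T_{\eta_{i'}}$.

(iii) $|\langle b_{J_i},x^l_i\rangle-\gamma^l_b|\le\eta_{i'}$ for each infinite branch $b$ of $T_{\eta_{i'}}$.

Fix $i_1<\dots<i_{2d}$ in $M$. Write $\Delta_{[1,d]}=\sum_{s=1}^{2d}y_s$, where $y_{2l-1}=x^l_{i_{2l-1}}$ and $y_{2l}=-x^l_{i_{2l}}$. Call $L_s=J_{i_s}$ the $s$-th *layer*.

Define $\tilde p_J$ and $\tilde P$ like $p_J(\Delta_{[1,d]})$ and $P_{>a}(\Delta_{[1,d]})$, but with each number $\langle Ew_{J'},\Delta_{[1,d]}\rangle$ replaced by
$$\sum_s\langle Ew_{J'\cap L_s},y_s\rangle. \tag{11}$$
By (10) and the triangle inequality, $P_{>a}(\Delta_{[1,d]})\le\tilde P+1$.

**Claim.** *$\tilde p_J\le8r^{1/q}$ for every finite interval $J$.*

*Proof of the Claim.* We may assume that $J$ meets a layer. Let $L_{s_0}$ be the first layer it meets, and put $k=\max L_{s_0}$ and $\eta=k^{-2}$. The summand $s_0$ contributes at most $1$ to $\tilde p_J$.

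Let $A$ be allowed for $J$. Then $\sigma(v)\le k$ on $A$, and so $|A|\le k$. Fix $v\in A$, a node $w\succeq v$, and intervals $J'\subset J$ and $E$. We show that
$$\Big|\sum_{s>s_0}\langle Ew_{J'\cap L_s},y_s\rangle\Big|\le6h(v)+4d\eta. \tag{12}$$
Only layers with $s>s_0$ are considered from now on.

By (i), each summand in (12) has modulus at most $h(v)+\eta$. This proves (12) if $h(v)\le\eta$. Otherwise let $u\succeq v$ be the last initial segment of $w$ which belongs to $T_\eta$.

The restrictions by $J'$ and $E$ retain a consecutive run of terms of $w$, of which only the first and last can be cut. Set aside the layers containing the weights of these two terms. The layers strictly between these two weights are *full*, in the sense that $Ew_{J'\cap L_s}=w_{L_s}$. All other layers contribute zero.

Consider the full layers lying entirely below $\sigma(u)$. They are consecutive. If there are any, then by (ii) the node $u$ lies on an infinite branch $b$ of $T_\eta$, and $w_{L_s}=b_{L_s}$ for each of them. By (iii), each of their summands is within $\eta$ of the corresponding $\pm\gamma^l_b$. These numbers cancel in pairs, except for at most two, each of modulus at most $h(v)$.

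Now consider the remaining full layers which contain the weight of some term of $w$. Set aside the first two. The second, if it exists, lies above $\sigma(u)$. It therefore contains $\sigma(u')$ for an initial segment $u'$ of $w$ with $h(u')\le\eta$. By (i) applied to $u'$, every later layer contributes at most $2\eta$.

At most four layers were set aside, and there are at most $2d$ layers in all. This proves (12). Taking the $\ell_q$-sum over $A$ and using $k\ge4d$, we get
$$\tilde p_J\le1+6r^{1/q}+4dk\eta\le8r^{1/q}.\qquad ∎$$

In a disjoint collection of intervals $J$, fewer than $2d$ meet two or more layers. Those which meet only the layer $L_s$ contribute at most $P(y_s)^4\le1$ to the sum of fourth powers. By the Claim,
$$\tilde P^4\le2d\,(8^4r^{4/q}+1).$$
Hence $P_{>a}(\Delta_{[1,d]})\le10r^{1/q}d^{1/4}+1\le11r^{1/q}d^{1/4}$. ∎

## References

[AAT] S. A. Argyros, A. D. Arvanitakis and A. G. Tolias, *Saturated extensions, the attractors method and Hereditarily James Tree Spaces*, in "Methods in Banach Space Theory," London Math. Soc. Lecture Note Ser. 337, 2006; arXiv:0807.2392.

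[AM] S. A. Argyros and P. Motakis, *A dual method of constructing hereditarily indecomposable Banach spaces*, Positivity **20** (2016), 625–662.

[AT] S. A. Argyros and A. Tolias, *Methods in the theory of hereditarily indecomposable Banach spaces*, Mem. Amer. Math. Soc. **170** (2004), no. 806.

[BL] B. Beauzamy and J.-T. Lapresté, "Modèles étalés des espaces de Banach," Hermann, Paris, 1984.

[F] V. Ferenczi, *Quotient hereditarily indecomposable Banach spaces*, Canad. J. Math. **51** (1999), 566–584.

[GhM] N. Ghoussoub and B. Maurey, *$G_\delta$-embeddings in Hilbert space*, J. Funct. Anal. **61** (1985), 72–97.

[G] W. T. Gowers, *A Banach space not containing $c_0$, $\ell_1$ or a reflexive subspace*, Trans. Amer. Math. Soc. **344** (1994), 407–420.

[GM] W. T. Gowers and B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. **6** (1993), 851–874.

[H] J. Hagler, *A counterexample to several questions about Banach spaces*, Studia Math. **60** (1977), 289–308.

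[LT] J. Lindenstrauss and L. Tzafriri, "Classical Banach Spaces I," Springer-Verlag, 1977.

[MR] B. Maurey and H. P. Rosenthal, *Normalized weakly null sequences with no unconditional subsequence*, Studia Math. **61** (1977), 77–98.

[OR] E. Odell and H. P. Rosenthal, *A double-dual characterization of separable Banach spaces containing $\ell^1$*, Israel J. Math. **20** (1975), 375–384.

[ORS] E. Odell, H. P. Rosenthal and Th. Schlumprecht, *On weakly null FDD's in Banach spaces*, Israel J. Math. **84** (1993), 333–351; arXiv:math/9207207.

[OS] E. Odell and Th. Schlumprecht, *On impossible extensions of Krivine's Theorem*, arXiv:math/9308205.

[R] H. P. Rosenthal, *A characterization of Banach spaces containing $\ell_1$*, Proc. Nat. Acad. Sci. USA **71** (1974), 2411–2413.

[S] Th. Schlumprecht, *An arbitrarily distortable Banach space*, Israel J. Math. **76** (1991), 81–95.

[T] A. Tarski, *A lattice-theoretical fixpoint theorem and its applications*, Pacific J. Math. **5** (1955), 285–309.
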